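\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage{microtype}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KW}{\operatorname{KW}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Free abelian fundamental groups]{Free abelian fundamental groups of small simplicial complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The least number of vertices of a simplicial complex with fundamental group $\ZZ^n$ was known to lie between constant multiples of $n^{3/4}$ and $n$, and Frick and Superdock conjectured that it grows linearly. We prove that this number is $n^{1-o(1)}$ and that it is $o(n)$, which determines the exponent and disproves the conjecture. The lower bound comes from a general inequality: in every finite complex, the rank of the cup product on the first real cohomology is at most almost linear in the number of edges.

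As further applications we find the exponent of the Karoubi--Weibel invariant for all right-angled Artin groups and its order of magnitude for finite cyclic groups. We also show that complexes on $N$ vertices have $\exp(N^{5/2+o(1)})$ different fundamental groups.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Every finitely presented group $G$ is the fundamental group of a finite connected simplicial complex, and the least possible number of vertices of such a complex is the \emph{Karoubi--Weibel invariant} $\KW(G)$. D.~Govc, W.~Marzantowicz, {\L}.~P.~Michalak and P.~Pave\v{s}i\'c \cite{GMMP} recently listed, up to free factors, the groups with $\KW(G)\le 8$. Here we ask which groups can be realized when the number of vertices is large.

The basic test case is $\ZZ^n$. F.~Frick and M.~Superdock \cite{FS} proved that $\KW(\ZZ^n)$ lies between constant multiples of $n^{3/4}$ and $n$, and conjectured a linear lower bound. Our main result shows that the conjecture is false, although it predicts the right exponent:\\[2mm]
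{\bf Theorem \ref{thm:main}} \emph{There is a constant $C$ such that for all $n\ge 3$}
\[
n\,e^{-C\sqrt{\log n}}\ \le\ \KW(\ZZ^n)\ \le\ C\,n\,\sqrt{\frac{\log\log n}{\log n}}.
\]

The upper bound is given by an explicit construction. The lower bound is a case of an inequality valid for all complexes. For a space or a group $X$, let $\rho(X)$ be the dimension of the image of the cup product $H^1(X;\RR)\otimes H^1(X;\RR)\to H^2(X;\RR)$. The second Betti number of a complex with $m$ edges can be of order $m^{3/2}$, but the part spanned by products is always much smaller:\\[2mm]
{\bf Theorem \ref{thm:cup}} \emph{There is a constant $C$ such that every finite simplicial complex $K$ with $m\ge1$ edges satisfies $\rho(K)\le m\,e^{C\sqrt{\log m}}$.}

\medskip

The tools developed for the construction also tell us how fast the list of \cite{GMMP} grows with the number of vertices:\\[2mm]
{\bf Theorem \ref{thm:count}} \emph{There are constants $c,C>0$ such that, for all large $N$, the number of isomorphism classes of groups with $\KW(G)\le N$ lies between $2^{cN^{5/2}}$ and $2^{CN^{5/2}\log N}$. The same bounds hold for the number of freely indecomposable such groups.}

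\subsection{Prior work.}

The invariant $\KW$ was introduced by I.~Babenko and T.~Moulla \cite{BM} in terms of the covering type of M.~Karoubi and C.~Weibel \cite{KW}. They showed that it equals the vertex number used above and estimated it for several families. For a right-angled Artin group with $n$ generators and $m$ commutation relations their bounds are of order $\sqrt n+m^{1/3}$ from below and $n+m$ from above, and for $\ZZ_m$ their upper bound is of order $\log m$. They also bounded the number of groups without free factors and with $\KW(G)\le N$ by $2^{O(N^3\log N)}$.

Frick and Superdock \cite{FS} realized $\ZZ^n$ on $4n+(-1)^{n+1}$ vertices for $n\ge 7$, using orthogonal $1$-factorizations, and the remaining values of $n$ were supplied in \cite{GMMP}. The lower bound of order $n^{3/4}$ in \cite{FS} rests on a fractional Sylvester--Gallai theorem. The same paper asks for analogous estimates for $(\ZZ_m)^n$.

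The corresponding problem for homology is better understood. A.~Newman \cite{Newman} proved that the number of vertices needed to realize a finite abelian group $A$ as the torsion subgroup of $H_1$ is of order $\sqrt{\log|A|}$. This gives at least $2^{cN^2}$ different fundamental groups on $N$ vertices, but it does not prescribe these groups. Both \cite{Newman} and \cite{FS} reduce the size of a complex by identifying vertices according to a colouring.

\subsection{Our contributions.}

Our first step is to show that any family of equalities between the edges of a complex can be imposed on its fundamental group at the cost of a constant factor in the number of vertices. The proof uses the edge-colouring method of routing that is familiar from Clos switching networks. It follows that $\KW(G)$ is at most a constant times the square root of the size of any presentation of $G$.

This alone gives only a linear bound for $\ZZ^n$, which needs $\binom n2$ relations. To go below it, we let a single edge enforce about $\log n/\log\log n$ commutation relations, while all auxiliary edges are shared many times. The construction was suggested by the discovery of M.~Fr\k{a}czyk, S.~Mellick and A.~Wilkens \cite{FMW} that ideal Poisson--Voronoi cells in a product of trees meet along unbounded walls. It also resembles D.~Uhlig's mass production of Boolean circuits \cite{Uhlig}. Our argument is elementary and uses neither result.

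For the lower bound we prove that every family of triangles that is dense enough relative to its edges contains a subfamily with many triangles and few cohomology classes (Theorem \ref{thm:structure}). Cup products cannot take arbitrary values on such a subfamily. The proof draws on three known principles. An extremal substructure has good expansion, as in the work of J.~Koml\'os and E.~Szemer\'edi \cite{KS}. Expansion of links restricts harmonic cocycles, as in H.~Garland's method \cite{Garland}. Expansion of small sets bounds the dimension of a space of slowly varying functions, as in the work of S.~Arora, B.~Barak and D.~Steurer \cite{ABS}. The links that we obtain expand too weakly for Garland's vanishing theorem to apply. We show instead that no harmonic cocycle can be concentrated on few edges.

\subsection{Organization of the paper.}

Section \ref{sec:presentations} explains how to turn presentations into complexes with few vertices. Section \ref{sec:construction} contains the construction for $\ZZ^n$. In Section \ref{sec:cup}, whose lower bounds are independent of the two preceding sections, we prove the cup product inequality and complete the proof of the main theorem. Section \ref{sec:applications} treats other families of groups and the counting problem, and ends with the questions that remain open.

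\section{Complexes built from presentations}\label{sec:presentations}

\subsection{Basic facts and notions}

All complexes are finite, and logarithms are natural. Let $L$ be a simplicial complex, not necessarily connected, and let $A$ be a subgraph of $L$ that contains every vertex. The complex $L\cup CA$, obtained by attaching a cone along $A$, is connected and has one vertex more than $L$. The edges through the apex form a spanning tree. Hence $\pi_1(L\cup CA)$ is generated by symbols $[u,v]$, one for each oriented edge of $L$, subject to the relations
\begin{equation}\label{eq:edgepath}
\begin{gathered}
[v,u]=[u,v]^{-1},\qquad [u,v]=1\ \text{ if } uv\in A,\\
[u,v][v,w]=[u,w]\ \text{ if } uvw\in L.
\end{gathered}
\end{equation}

\subsection{Labelled complexes}

A \emph{labelled complex} over a finite set $S$ is a simplicial complex $L$ of dimension at most $2$ in which every oriented edge has a label $\lambda(u,v)\in S\cup S^{-1}\cup\{1\}$. We require that $\lambda(v,u)=\lambda(u,v)^{-1}$ and that every element of $S$ occurs as a label. The group of $L$ is
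\[
\Gamma(L)=\big\langle\, S\ \big|\ \lambda(u,v)\lambda(v,w)\lambda(w,u)=1 \text{ for all triangles } uvw\in L\,\big\rangle .
\]
Labels may be repeated in any manner.

\begin{proposition}\label{prop:labelled}
If a labelled complex $L$ has $N\ge1$ vertices, then $\KW(\Gamma(L))\le 4N$.
\end{proposition}

\begin{proof}
For each $s\in S$ list the oriented edges with label $s$ as $e_1,\dots,e_r$, and call the ordered pairs $(e_1,e_2),\dots,(e_{r-1},e_r)$ \emph{ties}. An oriented edge is the first member of at most one tie and the second member of at most one tie.

Let $V$ be the vertex set of $L$, and let $V'$ and $V''$ be two new copies of $V$. Form a bipartite multigraph on $V'\cup V''$ with one edge $u'x''$ for each tie $((u,v),(x,y))$. Its degrees are at most $N-1$. By K\H{o}nig's theorem its edges can be coloured with a set $Q$ of $N-1$ colours so that edges with a common end have different colours.

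Regard the elements of $V'\cup V''\cup Q$ as new vertices. For each tie $((u,v),(x,y))$, with colour $c$, add to $L$ the five triangles
\[
\{u,v,u'\},\quad \{u',v,c\},\quad \{u',x'',c\},\quad \{x'',y,c\},\quad \{x,y,x''\}
\]
together with their faces, and call the result $L'$. Let $A$ consist of all vertices of $L'$, the edges of $L$ labelled $1$, the edges of $L'$ of the form $uu'$ or $uu''$ with $u\in V$, and all edges of $L'$ that join $V$ to $Q$ or $V'$ to $V''$. In the presentation \eqref{eq:edgepath} of $\pi_1(L'\cup CA)$, the five triangles give the relations
\[
[u,v]=[u',v]=[u',c]=[x'',c]=[x'',y]=[x,y].
\]
The four middle edges are not in $A$, and each of them is used by this tie only. For $u'v$ and $x''y$ this holds because a tie is determined by its first member and also by its second member. For $u'c$ and $x''c$ it follows from the choice of the colouring. We may therefore eliminate these four generators, which leaves the single relation $[u,v]=[x,y]$. After doing so for all ties we obtain $\pi_1(L'\cup CA)\cong\Gamma(L)$. The number of vertices is at most $3N+(N-1)+1$.
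\end{proof}

\begin{theorem}\label{thm:presentation}
Let $L$ be a labelled complex on $N\ge0$ vertices. Suppose that $G$ is obtained from the presentation of $\Gamma(L)$ by adding $g$ generators and relators of total length $\ell$, where $g+\ell\ge1$. Then
\[
\KW(G)\le 4N+12\big\lceil\sqrt{g+\ell}\,\big\rceil .
\]
In particular, a group with $g$ generators and defining relators of total length $\ell$ has $\KW(G)\le 12\lceil\sqrt{g+\ell}\,\rceil$.
\end{theorem}

\begin{proof}
Replace each added relator $s_1\cdots s_j$ by the $j$ relators $p_{i-1}s_ip_i^{-1}$, where $p_1,\dots,p_{j-1}$ are new generators and $p_0=p_j=1$. For each of the $g$ added generators $s$ include also the trivial relator $s\cdot s^{-1}\cdot 1$. This gives $g+\ell$ words, each with three entries.

Put $M=\lceil\sqrt{g+\ell}\,\rceil$. The $M^2$ triangles $\{(1,i),(2,j),(3,i+j)\}$ on the vertex set $\{1,2,3\}\times\ZZ_M$ have no edges in common, so we can write our words around $g+\ell$ of them. The disjoint union of $L$ and the complex formed by these triangles is a labelled complex with group $G$ and at most $N+3M$ vertices. Now apply Proposition \ref{prop:labelled}.
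\end{proof}

\section{Complexes on $o(n)$ vertices}\label{sec:construction}

The usual way to make $a$ and $b$ commute is to spend an edge $x$ on the two triangles $x=ab$ and $x=ba$. The next example shows how the same edge can do more.

\begin{example}
Suppose it is already known that $a_1$ commutes with $b_2$ and that $a_2$ commutes with $b_1$. Then the three triangles
\[
x=(a_2a_1)(b_1b_2)=(a_2b_1)(a_1b_2)=(b_1b_2)(a_2a_1)
\]
force both $a_1b_1=b_1a_1$ and $a_2b_2=b_2a_2$. This is a saving if the bracketed words and the two assumed relations can be shared by many different edges $x$.
\end{example}

We arrange this sharing by indexing the generators with strings.

\begin{proposition}\label{prop:construction}
Let $k\ge2$ and $q\ge k^2$ be integers, let $W=(\ZZ_q)^k$, and let $S$ be a set of $n$ elements. Suppose there are maps $f_s,g_s\colon W\to S$, for $1\le s\le k-1$, such that the sets $f_s(W)\times g_s(W)$ cover $S\times S$. Then $\KW(\ZZ^n)\le 48q^k$.
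\end{proposition}

\begin{proof}
For $u,v\in W$ and $1\le s\le k-1$ put
\begin{align*}
a_s=a_s(u,v)&=f_s(u_1,\dots,u_s,v_{s+1},\dots,v_k),\\
b_s=b_s(u,v)&=g_s(v_1,\dots,v_s,u_{s+1},\dots,u_k).
\end{align*}
For $1\le t\le k$ define two words of length $k-1$ in the alphabet $S$:
\begin{align*}
Y_t(u,v)&=(a_{k-1}a_{k-2}\cdots a_t)(b_1b_2\cdots b_{t-1}),\\
Z_t(u,v)&=(a_{t-1}a_{t-2}\cdots a_1)(b_tb_{t+1}\cdots b_{k-1}).
\end{align*}
The indices of the letters $a$ decrease, those of the letters $b$ increase, and a bracket may be empty. The coordinate $v_t$ enters $a_s$ only for $s<t$ and enters $b_s$ only for $s\ge t$. Thus $Y_t(u,v)$ does not depend on $v_t$. In the same way, $Z_t(u,v)$ does not depend on $u_t$.

\smallskip
{\bf Step 1:} \emph{the complex.} Let $p_t\colon W\to(\ZZ_q)^{k-1}$ delete the $t$th coordinate. The vertices of $L$ are the elements of two copies $W'$, $W''$ of $W$ and the pairs $(t,d)$ with $1\le t\le k$ and $d\in(\ZZ_q)^{k-1}$. There are $2q^k+kq^{k-1}\le 3q^k$ of them. For all $u,v\in W$ and $1\le t\le k$ we take the triangle
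\[
\{u',\,v'',\,c\},\qquad\text{where } c=(t,p_t(u+v)).
\]
Give every edge its own label, writing $x_{uv}$, $y_{uc}$ and $z_{cv}$ for the labels of $(u',v'')$, $(u',c)$ and $(c,v'')$. The relations of $\Gamma(L)$ are $x_{uv}=y_{uc}z_{cv}$.

\smallskip
{\bf Step 2:} \emph{the additional relations.} Let $G$ be obtained from $\Gamma(L)$ by adding the generators $S$ and the following relations, for all $u,v\in W$:
\begin{itemize}
\item[(R1)] $y_{uc}=Y_t(u,v)$ and $z_{cv}=Z_t(u,v)$, where $1\le t\le k$ and $c=(t,p_t(u+v))$;
\item[(R2)] $a_s(u,v)$ commutes with $b_r(u,v)$ whenever $s\ne r$.
\end{itemize}
We count these without repetitions. The pair $(u,c)$ determines $t$ and all coordinates of $v$ except $v_t$, so it determines the word $Y_t(u,v)$. Likewise $(c,v)$ determines $Z_t(u,v)$. Hence (R1) consists of $2kq^{2k-1}$ relators of length $k$, and their total length is at most $2q^{2k}$.

In (R2), the pair $(a_s,b_r)$ does not depend on $u_r$ if $s<r$, and does not depend on $v_s$ if $s>r$. So there are at most $k^2q^{2k-1}\le q^{2k}$ relators, each of length $4$. Finally, the covering assumption gives $n^2\le(k-1)q^{2k}$, and so $n\le q^{2k}$. Thus Theorem \ref{thm:presentation} applies with $g+\ell\le 7q^{2k}$, and
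\[
\KW(G)\le 4\cdot3q^k+12\cdot3q^k=48q^k .
\]

\smallskip
{\bf Step 3:} \emph{the group.} Eliminating the labels of $L$, we see that $G$ is generated by $S$, subject to (R2) and to the relations
\begin{equation}\label{eq:consecutive}
Y_t(u,v)Z_t(u,v)=Y_{t+1}(u,v)Z_{t+1}(u,v),\qquad 1\le t\le k-1 .
\end{equation}
Fix $u,v,t$ and abbreviate
\[
U=(a_{k-1}\cdots a_{t+1})(b_1\cdots b_{t-1}),\qquad V=(a_{t-1}\cdots a_1)(b_{t+1}\cdots b_{k-1}).
\]
The right side of \eqref{eq:consecutive} is the word $Ub_ta_tV$. On the left side, (R2) lets us move $a_t$ past $b_1\cdots b_{t-1}$ and $b_t$ past $a_{t-1}\cdots a_1$, which gives $Ua_tb_tV$. In the presence of (R2), relation \eqref{eq:consecutive} is therefore equivalent to $a_tb_t=b_ta_t$.

We have found a presentation of $G$ whose relators are all commutators of elements of $S$. Exchanging the last $k-t$ coordinates of $u$ and $v$ is a bijection of $W\times W$, so $(a_t,b_t)$ runs through all of $f_t(W)\times g_t(W)$. By the covering assumption every commutator occurs, and $G\cong\ZZ^n$.
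\end{proof}

\begin{theorem}\label{thm:upper}
We have $\KW(\ZZ^n)=O\big(n\sqrt{\log\log n/\log n}\,\big)$.
\end{theorem}

\begin{proof}
For large $n$ put
\[
j=\left\lfloor\sqrt{\frac{\log n}{3\log\log n}}\right\rfloor,\qquad k=j^2+1,\qquad q=\big\lceil (n/j)^{1/k}\big\rceil .
\]
Since $2k\log k\le(\frac23+o(1))\log n$, we have $(n/j)^{1/k}\ge k^2$. Consequently $q\ge k^2$ and
\[
n/j\ \le\ q^k\ \le\ (1+k^{-2})^k\,n/j\ \le\ 2n/j .
\]
Cover a set $S$ of $n$ elements by $j$ non-empty subsets with at most $q^k$ elements each. There are $k-1$ ordered pairs of these subsets. Let $f_s$ and $g_s$ map $W$ onto the two members of the $s$th pair. Proposition \ref{prop:construction} gives $\KW(\ZZ^n)\le 96n/j$.
\end{proof}

\section{Cup products and the number of edges}\label{sec:cup}

\subsection{Triple systems}

We will describe a $2$-complex only by the way its triangles are made up of edges. A \emph{triple system} is a set $T\subseteq A_1\times A_2\times A_3$, where $A_1,A_2,A_3$ are disjoint finite sets. We write $E(T)$ for the set of elements that occur in some triple, and $P(T)=|E(T)|$. For $X\subseteq E(T)$, let $T[X]$ be the set of triples with all three elements in $X$.

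For each pair $i<j$ consider the bipartite multigraph whose \emph{nodes} are the elements of $E(T)\cap(A_i\cup A_j)$ and which has one \emph{arc} $a_ia_j$ for each triple $(a_1,a_2,a_3)\in T$. The connected components of these three multigraphs are the \emph{links} of $T$. We use the same letter for a link and for its set of nodes. Every element lies in exactly two links, and every triple contributes an arc to exactly three links.

A \emph{cocycle} of $T$ is a function $\alpha\colon E(T)\to\RR$ such that
\[
\alpha(a_1)+\alpha(a_2)+\alpha(a_3)=0\qquad\text{for all }(a_1,a_2,a_3)\in T .
\]
A link $\Lambda\subseteq A_i\cup A_j$ with $i<j$ gives the cocycle $\sigma_\Lambda$ that equals $1$ on $\Lambda\cap A_i$, $-1$ on $\Lambda\cap A_j$, and $0$ elsewhere. Let $h(T)$ be the dimension of the space of cocycles modulo the span of all $\sigma_\Lambda$. Geometrically, the links are the vertices of the complex obtained by gluing the triangles along their edges and nowhere else, and $h(T)$ is the first Betti number of that complex.

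For cocycles $\alpha,\beta$ define a function $\alpha\wedge\beta$ on $T$ by
\[
(\alpha\wedge\beta)(a_1,a_2,a_3)=\alpha(a_1)\beta(a_2)-\alpha(a_2)\beta(a_1).
\]
Call $T$ \emph{independent} if these functions span $\RR^T$. Cocycles restrict to cocycles, so every subset of an independent system is independent.

\begin{lemma}\label{lem:independent}
If $T$ is independent, then $|T|\le P(T)+\binom{h(T)}{2}$.
\end{lemma}

\begin{proof}
Let $D\subseteq\RR^T$ consist of the functions $(a_1,a_2,a_3)\mapsto\gamma(a_1)+\gamma(a_2)+\gamma(a_3)$, where $\gamma\colon E(T)\to\RR$ is arbitrary. Then $\dim D\le P(T)$. If $\Lambda\subseteq A_1\cup A_2$ is a link, then a triple has $a_1\in\Lambda$ exactly when $a_2\in\Lambda$, and so
\[
(\sigma_\Lambda\wedge\beta)(a_1,a_2,a_3)=1_\Lambda(a_1)\beta(a_1)+1_\Lambda(a_2)\beta(a_2).
\]
Thus $\sigma_\Lambda\wedge\beta\in D$. By the cocycle condition, the formula for $\alpha\wedge\beta$ is unchanged by cyclic permutations of the indices, so the same conclusion holds for all links. Modulo $D$, the product $\wedge$ is therefore an alternating bilinear map on a space of dimension $h(T)$. Its values span $\RR^T/D$, which proves the inequality.
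\end{proof}

The next two subsections prove the following structural theorem.

\begin{theorem}\label{thm:structure}
There is a constant $C_0$ such that every non-empty triple system $T_0$ with
\[
|T_0|\ \ge\ P(T_0)\,e^{4C_0\sqrt{\log P(T_0)}}
\]
has a non-empty subset $T$ with $|T|\ge 2P(T)$ and $h(T)\le\sqrt{P(T)}$.
\end{theorem}

\subsection{Structural properties of an extremal subsystem}

Let $C_0\ge6$. Its value will be fixed at the end of the proof, and the constants $c_1,c_2$ below do not depend on it. Put $\varphi(s)=e^{C_0\sqrt{\log s}}$. If $T\subseteq T_0$ and the triple $\tau\in T$ contributes arcs to the links $\Lambda_1,\Lambda_2,\Lambda_3$ of $T$, set
\[
w_T(\tau)=\frac{1}{\varphi(P(T))\,\varphi(|\Lambda_1|)\,\varphi(|\Lambda_2|)\,\varphi(|\Lambda_3|)} .
\]
Choose a non-empty $T\subseteq T_0$ that maximizes
\[
\mu(T)=\frac1{P(T)}\sum_{\tau\in T}w_T(\tau),
\]
and write $E=E(T)$, $P=P(T)$ and $\mu=\mu(T)$. The assumption on $T_0$ gives $\mu\ge\mu(T_0)\ge1$. Since $w_T(\tau)\le1/\varphi(P)$ and $P\ge3$, it follows that
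\begin{equation}\label{eq:many}
|T|\ \ge\ P\varphi(P)\ \ge\ 2P .
\end{equation}
As $|T|\le P^3$, we also get $\sqrt{\log P}\ge C_0/2$. Hence
\[
\eps=\frac{C_0}{2\sqrt{\log P}}
\]
satisfies $0<\eps\le1$. By concavity of the square root,
\begin{equation}\label{eq:phi}
\varphi(s')/\varphi(s)\ge (s'/s)^\eps\qquad\text{for } 1\le s\le s'\le P .
\end{equation}

From now on a triple $\tau\in T$, and each of its three arcs, has \emph{weight} $w(\tau)=w_T(\tau)/\mu$. Let $d(a)$ be the total weight of the triples that contain $a$. We extend $w$ and $d$ additively to sets, so that $w(T)=P$ and $d(E)=3P$. For a set $X$ of nodes of a given link $\Lambda$, let $I(X)$ and $B(X)$ be the total weights of the arcs of $\Lambda$ with two ends and with exactly one end in $X$, respectively. Note that $d(X)=2I(X)+B(X)$.

\begin{lemma}\label{lem:expansion}
The system $T$ has the following properties.
\begin{itemize}
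\item[(a)] $d(a)\ge1$ for all $a\in E$.
\item[(b)] $w(T[X])\le(|X|/P)^\eps\,|X|$ for all $X\subseteq E$.
\item[(c)] $I(X)\le(|X|/|\Lambda|)^\eps\,d(X)$ for every link $\Lambda$ and all $X\subseteq\Lambda$.
\item[(d)] $B(X)\ge\frac\eps5\,d(X)$ for every link $\Lambda$ and all $X\subseteq\Lambda$ with $|X|\le|\Lambda|/2$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $X\ne\emptyset$. By the choice of $T$, every $T'\subseteq T$ satisfies
\begin{equation}\label{eq:extremal}
\frac1\mu\sum_{\tau\in T'}w_{T'}(\tau)\le P(T').
\end{equation}
On passing from $T$ to $T'$, none of the four factors in the denominator of $w_T(\tau)$ increases.

For (a), delete the triples that contain $a$. Then \eqref{eq:extremal} gives $P-d(a)\le P-1$.

For (b), take $T'=T[X]$. Then $P(T')\le|X|$, and \eqref{eq:phi} gives $w_{T'}(\tau)\ge(P/|X|)^\eps w_T(\tau)$ for all $\tau\in T'$. Now apply \eqref{eq:extremal}.

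For (c) and (d), delete the triples counted by $B(X)$. Each arc counted by $I(X)$ then lies in a link with at most $|X|$ nodes. So \eqref{eq:phi} and \eqref{eq:extremal} give
\[
P-B(X)+\big((|\Lambda|/|X|)^\eps-1\big)I(X)\le P .
\]
Thus $(|\Lambda|/|X|)^\eps I(X)\le I(X)+B(X)\le d(X)$, which is (c). If $|X|\le|\Lambda|/2$, then $B(X)\ge(2^\eps-1)I(X)\ge\frac\eps2I(X)$. Hence $d(X)\le(\frac4\eps+1)B(X)$, which implies (d).
\end{proof}

For a function $f$ on a link $\Lambda$ put
\[
\|f\|_\Lambda=\Big(\sum_{a\in\Lambda}d(a)f(a)^8\Big)^{1/8},\qquad
\mathcal E_\Lambda(f)=\sum_{aa'}w(aa')\,\big(f(a)-f(a')\big)^8,
\]
where sums over $aa'$ run through the arcs of $\Lambda$. Let $\overline f$ be the mean of $f$ with respect to the weights $d(a)$, regarded as a constant function. Property (d) gives a Poincar\'e inequality by a standard argument (cf.\ \cite{Matousek}).

\begin{lemma}\label{lem:poincare}
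Every function $f$ on a link $\Lambda$ satisfies
\[
\|f-\overline f\|_\Lambda^8\le(80/\eps)^8\,\mathcal E_\Lambda(f).
\]
\end{lemma}

\begin{proof}
Suppose first that $f\ge0$ is supported on at most half of the nodes. Apply Lemma \ref{lem:expansion}(d) to the sets $\{f^8>t\}$ and integrate over $t>0$. Together with H\"older's inequality this yields
\begin{align*}
\tfrac\eps5\|f\|_\Lambda^8&\le\sum_{aa'}w(aa')\,|f(a)^8-f(a')^8|\\
&\le 8\sum_{aa'}w(aa')\,|f(a)-f(a')|\max\{f(a),f(a')\}^7
\le 8\,\mathcal E_\Lambda(f)^{1/8}\|f\|_\Lambda^7 .
\end{align*}
So $\|f\|_\Lambda^8\le(40/\eps)^8\mathcal E_\Lambda(f)$ in this case.

For general $f$, let $b$ be a median of $f$ for the counting measure, and apply this inequality to the positive and negative parts of $f-b$. Their values of $\mathcal E_\Lambda$ add up to at most $\mathcal E_\Lambda(f)$, so $\|f-b\|_\Lambda^8\le(40/\eps)^8\mathcal E_\Lambda(f)$. By Jensen's inequality $\|\overline f-b\|_\Lambda\le\|f-b\|_\Lambda$, and hence $\|f-\overline f\|_\Lambda\le2\|f-b\|_\Lambda$.
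\end{proof}

\subsection{Harmonic cocycles}

Equip $\RR^E$ with the inner product $\langle\alpha,\beta\rangle=\sum_a d(a)\alpha(a)\beta(a)$. A cocycle is \emph{harmonic} if it is orthogonal to every $\sigma_\Lambda$. The harmonic cocycles form a space of dimension $h(T)$.

\begin{proposition}\label{prop:spread}
There is an absolute constant $c_2$ such that every harmonic cocycle $\alpha$ with $\langle\alpha,\alpha\rangle=1$ satisfies
\[
\alpha(a)^2\le e^{c_2/\eps^2}P^{-3/4}\qquad\text{for all } a\in E .
\]
\end{proposition}

\begin{proof}
Put $M=\sum_{a\in E}d(a)\alpha(a)^8$ and $M_\Lambda=\|\alpha\|_\Lambda^8$. Then $M>0$ and $\sum_\Lambda M_\Lambda=2M$. Let $\kappa\ge1$ be a parameter, to be chosen in Step 1, and put
\[
t_\Lambda=\kappa M_\Lambda/|\Lambda| .
\]
If a triple $\tau$ contributes an arc to $\Lambda$, let $a_{\tau,\Lambda}$ be the element of $\tau$ that is not an end of this arc. Summing over all such $\tau$, define
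\[
J_\Lambda=\sum_\tau w(\tau)\min\{\alpha(a_{\tau,\Lambda})^8,\,t_\Lambda\},\qquad J=\sum_\Lambda J_\Lambda .
\]
We bound $J$ from below using the expansion of links, and from above using Lemma \ref{lem:expansion}(b).

\smallskip
{\bf Step 1:} \emph{the lower bound for $J$.} Fix a link $\Lambda$ with $M_\Lambda>0$ and consider the function $f=\sigma_\Lambda\alpha$ on $\Lambda$. Since $\alpha$ is harmonic, $\overline f=0$. Since $\alpha$ is a cocycle, the arc $aa'$ contributed by $\tau$ satisfies
\[
|f(a)-f(a')|=|\alpha(a)+\alpha(a')|=|\alpha(a_{\tau,\Lambda})| .
\]
Let $F$ be the truncation of $f$ to the interval $[-t_\Lambda^{1/8},t_\Lambda^{1/8}]$. Truncation does not increase differences, so $\mathcal E_\Lambda(F)\le2^8J_\Lambda$.

Next, $|F-f|\le t_\Lambda^{-7/8}f^8$ at every node, which gives $|\overline F|\le t_\Lambda^{-7/8}M_\Lambda/d(\Lambda)$. By Lemma \ref{lem:expansion}(a) we have $d(\Lambda)\ge|\Lambda|$, and therefore
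\[
\|\overline F\|_\Lambda^8\le\frac{M_\Lambda^8}{(t_\Lambda\, d(\Lambda))^7}\le\kappa^{-7}M_\Lambda .
\]
Lemma \ref{lem:poincare} now shows that
\begin{equation}\label{eq:truncated}
\|F\|_\Lambda^8\le 2^7\big((160/\eps)^8J_\Lambda+\kappa^{-7}M_\Lambda\big).
\end{equation}

Let $X_t=\{a\in\Lambda\mid\alpha(a)^8>t\}$. We always have $I(X_t)\le d(X_t)$. For $t\ge t_\Lambda$, part (a) of Lemma \ref{lem:expansion} gives $|X_t|\le M_\Lambda/t_\Lambda=|\Lambda|/\kappa$, and then part (c) gives $I(X_t)\le\kappa^{-\eps}d(X_t)$. Splitting the integral at $t_\Lambda$, we obtain
\begin{equation}\label{eq:minimum}
\sum_{aa'}w(aa')\min\{\alpha(a)^8,\alpha(a')^8\}=\int_0^\infty I(X_t)\,dt
\le\|F\|_\Lambda^8+\kappa^{-\eps}M_\Lambda .
\end{equation}
For links with $M_\Lambda=0$ the left side vanishes.

If three real numbers have sum zero, then the second largest of their absolute values is at least half of the largest. Since
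\[
M=\sum_{\tau=(a_1,a_2,a_3)\in T}w(\tau)\big(\alpha(a_1)^8+\alpha(a_2)^8+\alpha(a_3)^8\big),
\]
it follows that $M$ is at most $3\cdot2^8$ times the sum, over all links, of the left side of \eqref{eq:minimum}. By \eqref{eq:truncated} and \eqref{eq:minimum} there is thus an absolute constant $c_1\ge1$ with
\[
M\le c_1\big(\eps^{-8}J+\kappa^{-\eps}M\big).
\]
We choose $\kappa=(2c_1)^{1/\eps}$, put $\kappa_1=2c_1\eps^{-8}$, and conclude that
\begin{equation}\label{eq:Jlower}
J\ge M/\kappa_1 .
\end{equation}

\smallskip
{\bf Step 2:} \emph{the upper bound for $J$.} For $a\in E$ put $g(a)=\alpha(a)^8+t_\Lambda+t_{\Lambda'}$, where $\Lambda$ and $\Lambda'$ are the two links that contain $a$. By Lemma \ref{lem:expansion}(a),
\begin{equation}\label{eq:g}
\sum_{a\in E}g(a)\le M+\sum_\Lambda|\Lambda|\,t_\Lambda\le 3\kappa M .
\end{equation}
Let $g_\tau$ be the least value of $g$ on the three elements of $\tau$. If $\tau$ contributes an arc to $\Lambda$, then $g\ge t_\Lambda$ at both ends of this arc and $g\ge\alpha^8$ at the third element. So $\min\{\alpha(a_{\tau,\Lambda})^8,t_\Lambda\}\le g_\tau$. For every $\theta>0$ we deduce that
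\begin{align*}
\min\{\alpha(a_{\tau,\Lambda})^8,t_\Lambda\}
&\le\min\{\alpha(a_{\tau,\Lambda})^8,\theta\}+\max\{g_\tau-\theta,0\}\\
&\le\theta^{3/4}\alpha(a_{\tau,\Lambda})^2+\max\{g_\tau-\theta,0\}.
\end{align*}
Multiply by $w(\tau)$ and sum. As $\Lambda$ runs through the three links of $\tau$, the element $a_{\tau,\Lambda}$ runs through the three elements of $\tau$. With $U_t=\{a\in E\mid g(a)>t\}$ we get
\[
J\le\theta^{3/4}\langle\alpha,\alpha\rangle+3\int_\theta^\infty w(T[U_t])\,dt .
\]
By \eqref{eq:g} we have $\int_0^\infty|U_t|\,dt\le3\kappa M$, and $|U_t|\le3\kappa M/\theta$ for $t\ge\theta$. Lemma \ref{lem:expansion}(b) therefore gives
\begin{equation}\label{eq:Jupper}
J\le\theta^{3/4}+9\kappa M\Big(\frac{3\kappa M}{\theta P}\Big)^{\eps}.
\end{equation}

\smallskip
{\bf Step 3:} \emph{comparison.} Take $\theta=RM/P$ with $R=3\kappa(18\kappa\kappa_1)^{1/\eps}$. The last term of \eqref{eq:Jupper} then equals $M/(2\kappa_1)$. By \eqref{eq:Jlower} we get $M\le2\kappa_1(RM/P)^{3/4}$, that is,
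\[
M^{1/4}\le2\kappa_1R^{3/4}P^{-3/4}.
\]
Both $\log\kappa$ and $\log\kappa_1$ are at most an absolute constant times $1/\eps$. Hence $2\kappa_1R^{3/4}\le e^{c_2/\eps^2}$ for an absolute constant $c_2$. Finally, $\alpha(a)^2\le M^{1/4}$ because $d(a)\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Fix $C_0\ge6$ with $C_0^2\ge32c_2$, and let $T$ be the subsystem chosen above. By \eqref{eq:many} it remains to bound $h=h(T)$. Let $\alpha_1,\dots,\alpha_h$ be an orthonormal basis of the space of harmonic cocycles. For $a\in E$, the sum $\sum_i\alpha_i(a)^2$ is the squared norm of the functional $\alpha\mapsto\alpha(a)$ on this space. By Proposition \ref{prop:spread} it is at most $e^{c_2/\eps^2}P^{-3/4}$. Moreover, $e^{c_2/\eps^2}=P^{4c_2/C_0^2}\le P^{1/8}$. Consequently
\[
h=\sum_{a\in E}d(a)\sum_{i=1}^h\alpha_i(a)^2\le3P\cdot P^{1/8}\cdot P^{-3/4}=3P^{3/8}.
\]
Since $\log P\ge C_0^2/4\ge9>8\log3$, this is at most $\sqrt P$.
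\end{proof}

\subsection{Results for complexes and for $\ZZ^n$}

\begin{theorem}\label{thm:cup}
There is a constant $C$ such that every finite simplicial complex $K$ with $m\ge1$ edges satisfies $\rho(K)\le m\,e^{C\sqrt{\log m}}$.
\end{theorem}

\begin{proof}
We may assume that $\rho(K)>0$, so that $m\ge3$. Order the vertices of $K$. Let $\Omega$ be the space of $2$-cochains spanned by all $\alpha\smile\beta-\beta\smile\alpha$, where $\alpha$ and $\beta$ are real $1$-cocycles. On a triangle $u<v<w$ this cochain has the value
\[
\alpha(uv)\beta(vw)-\alpha(vw)\beta(uv).
\]
Its class is $2[\alpha]\smile[\beta]$, so $\dim\Omega\ge\rho(K)$. Choose a set of $\dim\Omega$ triangles on which every real function is the restriction of an element of $\Omega$.

Let $A_1,A_2,A_3$ be disjoint copies of the edge set of $K$, and let $T_0$ consist of the triples $(uv,vw,uw)$ for the chosen triangles $u<v<w$. A cocycle $\alpha$ of $K$ gives a cocycle of $T_0$, equal to $\alpha$ on the first two copies and to $-\alpha$ on the third. By the choice of the triangles, $T_0$ is independent.

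If $T_0$ had a subset $T$ as in Theorem \ref{thm:structure}, then Lemma \ref{lem:independent} would give $2P(T)\le|T|\le\frac32P(T)$, which is impossible. Since $P(T_0)\le3m$, we conclude that
\[
\rho(K)\le|T_0|<3m\,e^{4C_0\sqrt{\log 3m}} .
\]
As $m\ge3$, the theorem follows.
\end{proof}

\begin{corollary}\label{cor:groups}
There is a constant $C$ such that every finitely presented group $G$ with $\rho=\rho(G)\ge1$ satisfies $\KW(G)\ge\sqrt\rho\;e^{-C\sqrt{\log\rho}}$.
\end{corollary}

\begin{proof}
Let $K$ be a connected complex with $N=\KW(G)$ vertices and $\pi_1(K)\cong G$. A space $K(G,1)$ can be obtained from $K$ by attaching cells of dimension at least $3$. So $H^i(G;\RR)\to H^i(K;\RR)$ is bijective for $i=1$ and injective for $i=2$, and $\rho(K)=\rho$. If $N^2\ge\rho$ there is nothing to prove. Otherwise $K$ has at most $N^2<\rho$ edges, and Theorem \ref{thm:cup} gives $\rho\le N^2e^{C\sqrt{\log\rho}}$.
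\end{proof}

The real cohomology of $\ZZ^n$ is an exterior algebra on $n$ generators of degree one, so $\rho(\ZZ^n)=\binom n2$. Corollary \ref{cor:groups} and Theorem \ref{thm:upper} together give our main result.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that for all $n\ge3$
\[
n\,e^{-C\sqrt{\log n}}\ \le\ \KW(\ZZ^n)\ \le\ C\,n\,\sqrt{\frac{\log\log n}{\log n}} .
\]
\end{theorem}

\begin{remark}
The complexes of Theorem \ref{thm:upper} have $O(n^2\log\log n/\log n)$ edges and $\rho=\binom n2$. Thus the factor $e^{C\sqrt{\log m}}$ in Theorem \ref{thm:cup} cannot be replaced by a constant, or even by $o(\log m/\log\log m)$.
\end{remark}

\section{Further applications}\label{sec:applications}

\subsection{Right-angled Artin groups and cyclic groups}

Theorem \ref{thm:presentation} and Corollary \ref{cor:groups} nearly match whenever $G$ has a presentation of size comparable to $\rho(G)$. We apply our bounds to two of the families studied in \cite{BM}.

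\begin{corollary}\label{cor:raag}
There is a constant $C$ such that the right-angled Artin group $G$ of any graph with $n\ge1$ vertices and $m$ edges satisfies
\[
\sqrt{n+m}\;e^{-C\sqrt{\log(n+m)}}\ \le\ \KW(G)\ \le\ 12\big\lceil\sqrt{n+4m}\,\big\rceil .
\]
\end{corollary}

\begin{proof}
The upper bound is Theorem \ref{thm:presentation}. The standard presentation complex of $G$ is a subcomplex of the $n$-torus with $n$ one-cells and $m$ two-cells, and the cohomology of the torus surjects onto its cohomology. Hence $b_1(G)=n$ and $\rho(G)=m$. If $m\ge n$, use Corollary \ref{cor:groups}. If $m<n$, use $\binom{\KW(G)}2\ge b_1(G)$, which gives $\KW(G)^2\ge2n>n+m$.
\end{proof}

\begin{corollary}\label{cor:cyclic}
For $m\ge2$ we have $\KW(\ZZ_m)=\Theta(\sqrt{\log m}\,)$.
\end{corollary}

\begin{proof}
Take generators $x_0,\dots,x_j$, where $j=\lfloor\log_2m\rfloor$, the relations $x_{i+1}=x_i^2$, and one more relation that expresses $x_0^m=1$ through the binary digits of $m$. This presentation has size $O(\log m)$, so Theorem \ref{thm:presentation} gives the upper bound.

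The lower bound is the known determinant estimate (see \cite{Kalai,Newman}). If $K$ has $N$ vertices, then $H_1(K;\ZZ)$ is the cokernel of an integer matrix with $r\le\binom N2$ rows, whose columns have Euclidean length at most $\sqrt3$. If this cokernel has order $m$, then some $r\times r$ minor is a non-zero multiple of $m$. By Hadamard's inequality $m\le3^{r/2}$.
\end{proof}

\subsection{Number of fundamental groups on $N$ vertices}

The exponent $5/2$ in Theorem \ref{thm:count} comes from the theorem of W.~G.~Brown, P.~Erd\H{o}s and V.~T.~S\'os \cite{BES} that the largest number of triangles in a complex on $N$ vertices without a triangulated $2$-sphere is of order $N^{5/2}$. The next lemma is a direct consequence of their upper bound, whose proof we recall.

\begin{lemma}\label{lem:BES}
If $\KW(G)\le N$, then $G$ is the fundamental group of a complex of dimension at most $2$ with at most $N$ vertices and at most $N^{5/2}$ triangles.
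\end{lemma}

\begin{proof}
Among the complexes of dimension at most $2$ with group $G$ and at most $N$ vertices, take one with the least number $f$ of triangles. It contains no triangulated $2$-sphere, since a triangle of such a sphere could be removed without changing the group. In particular, the links of two distinct vertices have no common cycle, and so have fewer than $N$ common edges. If the edge $e$ lies in $d_e$ triangles, it follows that $\sum_ed_e(d_e-1)\le N^3$. The Cauchy--Schwarz inequality gives $3f=\sum_ed_e\le N^2+\sqrt{N^2\cdot N^3}$.
\end{proof}

For the lower bound we must tell many groups apart up to abstract isomorphism. To this end we encode a generating tuple in the isomorphism type of a larger group, using a graph-wreath product (cf.\ \cite{KM}). Let $F$ be free on $s_1,\dots,s_r$. For a normal subgroup $U\unlhd F$ put
\[
H_U=\big((F/U)\ast\langle z\mid z^2\rangle\big)\big/\big\langle\!\big\langle\,[z,s_izs_i^{-1}]\ :\ 1\le i\le r\,\big\rangle\!\big\rangle ,
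\]
where square brackets now denote commutators.

\begin{lemma}\label{lem:rigid}
The groups $H_U$ are freely indecomposable. Among the subgroups $U$ for which $F/U$ is torsion-free, at most $(8r+4)^r$ give groups $H_U$ of any one isomorphism type.
\end{lemma}

\begin{proof}
Put $G=F/U$ and $z_g=gzg^{-1}$ for $g\in G$. Then $H_U=W\rtimes G$, where $W$ is the right-angled Coxeter group with generators $z_g$ in which $z_g$ commutes with $z_{gs_i}$ for all $g$ and $i$.

Suppose that $H_U$ acts on a tree without inversions and with trivial edge stabilizers. Each $z_g$ fixes exactly one vertex, and commuting generators fix the same vertex. Since the $s_i$ generate $G$, the group $W$ has a unique fixed vertex. As $W$ is normal, this vertex is fixed by $H_U$. Thus $H_U$ is freely indecomposable.

Now let $G$ be torsion-free. Then $W$ is the subgroup generated by all involutions of $H_U$, so it is determined by the abstract group. Every involution of a right-angled Coxeter group is conjugate to a product of distinct, pairwise commuting generators (see \cite[Theorem 12.3.4]{Davis}, applied to a finitely generated special subgroup that contains the involution). After conjugation by an element of $G$, one of these generators is $z_1$, and the others are of the form $z_{s_i^{\pm1}}$. So $H_U$ has at most $4^r$ conjugacy classes of involutions.

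For an involution $\iota$, let $D(\iota)\subseteq H_U/W$ be the image of the set of all $x\in H_U$ such that $x\iota x^{-1}$ commutes with $\iota$. We claim that
\[
D(z)=\{1,s_1^{\pm1},\dots,s_r^{\pm1}\}.
\]
The listed elements lie in $D(z)$ by definition. If $g$ is not listed and $x$ maps to $g$, then $xzx^{-1}$ is conjugate to $z_g$ in $W$. Killing all generators except $z_1$ and $z_g$ maps $W$ onto $\ZZ_2\ast\ZZ_2$. The images of $z$ and $xzx^{-1}$ are distinct involutions of this group, so they do not commute. This proves the claim.

Fix a group $H$ of the given isomorphism type, let $\overline H$ be its quotient by the subgroup generated by involutions, and choose representatives $\iota_j$ of its conjugacy classes of involutions. If $H_U\cong H$, then some isomorphism sends $z$ to one of the $\iota_j$. It induces an isomorphism $F/U\to\overline H$ that sends every $s_i$ into $D(\iota_j)$, and this set has at most $2r+1$ elements. The images of the $s_i$ determine $U$. Hence there are at most $4^r(2r+1)^r$ possibilities for $U$.
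\end{proof}

\begin{theorem}\label{thm:count}
There are constants $c,C>0$ such that, for all large $N$, the number of isomorphism classes of groups with $\KW(G)\le N$ lies between $2^{cN^{5/2}}$ and $2^{CN^{5/2}\log N}$. The same bounds hold for the number of freely indecomposable such groups.
\end{theorem}

\begin{proof}
Up to isomorphism there are at most $N2^{N^2}(N^3+1)^{N^{5/2}}$ complexes as in Lemma \ref{lem:BES}. This proves the upper bound.

For the lower bound choose an odd prime $p$ with $72p^2\le N\le288p^2$. The parabola $\Sigma=\{(t,t^2)\mid t\in\FF_p\}$ is a Sidon set in $\FF_p^2$, that is, a sum of two of its elements determines the summands up to order. Let $X$ be the complete tripartite graph on three copies of $\FF_p^2$, and consider the $p^5$ triangles $(v_1,v_2,v_3)$ with $v_1+v_2+v_3\in\Sigma$. For any set $\mathcal R$ of these triangles, let $X_{\mathcal R}$ be the complex obtained by attaching them to $X$.

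The vertex links of $X_{\mathcal R}$ are bipartite graphs, and by the Sidon property they have no $4$-cycles. A $2$-complex of equilateral Euclidean triangles whose links have girth at least $6$ is non-positively curved, and hence aspherical \cite[Chapters II.4 and II.5]{BH}. Thus $X_{\mathcal R}$ is aspherical, and its fundamental group is torsion-free.

Fix a spanning tree of $X$. The remaining edges give a basis $s_1,\dots,s_r$ of $F=\pi_1(X)$, with $r\le3p^4$. Write $\pi_1(X_{\mathcal R})=F/U_{\mathcal R}$. If one of our triangles $\tau$ is not in $\mathcal R$, then $\partial\tau$ is not null-homotopic in $X_{\mathcal R}$. Indeed, otherwise the aspherical complex $X_{\mathcal R\cup\{\tau\}}$ would be homotopy equivalent to $X_{\mathcal R}\vee S^2$. So the $2^{p^5}$ subgroups $U_{\mathcal R}$ are distinct. By Lemma \ref{lem:rigid}, the freely indecomposable groups $H_{U_{\mathcal R}}$ fall into at least
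\[
2^{p^5}(8r+4)^{-r}=2^{p^5-O(p^4\log p)}
\]
isomorphism classes.

It remains to count vertices. Label the edges of the spanning tree by $1$ and the other edges by the $s_i$. Then $X_{\mathcal R}$ is a labelled complex on $3p^2$ vertices with group $F/U_{\mathcal R}$. The group $H_{U_{\mathcal R}}$ is obtained by adding one generator and relators of total length $2+8r$. Since $3+8r\le25p^4$, Theorem \ref{thm:presentation} gives $\KW(H_{U_{\mathcal R}})\le12p^2+60p^2\le N$.
\end{proof}

\subsection{Powers of finite cyclic groups}

Frick and Superdock \cite{FS} asked whether their estimates have an analogue for $(\ZZ_m)^n$. The next corollary gives one.

\begin{corollary}\label{cor:torsion}
There are constants $c,C>0$ such that, for every fixed $m\ge2$ and all sufficiently large $n$,
\[
c\,n^{4/5}\ \le\ \KW\big((\ZZ_m)^n\big)\ \le\ C\,n\,\sqrt{\frac{\log\log n}{\log n}} .
\]
\end{corollary}

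\begin{proof}
If $p$ is a prime dividing $m$, then $H^2((\ZZ_m)^n;\FF_p)$ has dimension at least $\binom n2$. Every complex with this fundamental group therefore has at least $\binom n2$ triangles, and Lemma \ref{lem:BES} gives the lower bound.

For the upper bound add the relators $s^m$, for $s\in S$, in Step 2 of the proof of Proposition \ref{prop:construction}. With the parameters of Theorem \ref{thm:upper}, their total length $nm$ is at most $q^{2k}$ for large $n$. Then $g+\ell\le8q^{2k}$, and the bound $48q^k$ is unchanged.
\end{proof}

\begin{remark}
Three gaps remain. Theorem \ref{thm:main} determines the exponent of $\KW(\ZZ^n)$, but not the exact order of the factor $n^{-o(1)}$. The proof of Theorem \ref{thm:cup} uses real coefficients in an essential way, and we do not know the exponent for $(\ZZ_m)^n$. Finally, we do not know whether the factor $\log N$ in Theorem \ref{thm:count} is needed.
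\end{remark}

\end{document}
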